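# Low-rank matrix recovery at the information-theoretic threshold in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $m\times n$ matrix of rank $r$ has $d=r(m+n-r)$ degrees of freedom. Nuclear norm minimization needs up to $3d$ Gaussian measurements to recover it, and nonconvex methods such as Schatten-$p$ minimization aim to close this gap. We give a polynomial-time algorithm that recovers any fixed matrix of rank at most $r$ from $(1+\varepsilon)d$ measurements, for every rank, shape and condition number. For all small $p$, its iterates converge linearly to the global Schatten-$p$ minimizer. With noisy measurements it attains the minimax error with the sharp constant. We also prove that the minimax risk of low-rank matrix denoising is $(1+o(1))d$, which settles a conjecture of Donoho and Gavish for general matrices.

## 1. Introduction

Let $m\ge n\ge r\ge1$, $N=mn$ and $d=r(m+n-r)$. Note that $rm\le d\le N\le d^2$. Let $\mathcal V_r$ be the set of real $m\times n$ matrices of rank at most $r$. We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm, $\|\cdot\|_*$ for the nuclear norm, and $s_1\ge\dots\ge s_n$ for singular values.

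An unknown $X\in\mathcal V_r\subset\mathbb R^N$ is observed through
$$y=AX+\sigma w,$$
where $A\in\mathbb R^{M\times N}$ and $w\in\mathbb R^M$ have independent $N(0,1)$ entries. For $\sigma=0$ and $p\in[0,1]$, the Schatten-$p$ problem is
$$\min_Z\ \sum_i s_i(Z)^p\quad\text{subject to}\quad AZ=y. \tag{S$_p$}$$
For $p=0$ the objective is the rank. The reason for taking $p<1$ is the hope of needing fewer measurements than the convex case $p=1$. Algorithms for $p<1$, such as the method of Shen, Zhu, Hu, Li and Yang [1] for the penalized problem, are typically only shown to reach stationary points. We answer the underlying question: how few measurements can an efficient algorithm use?

### Previous results

*Unlimited computation.* Rank minimization recovers a fixed $X$ from $d+1$ measurements (see [2]). With $M<d$, every decoder fails for almost every rank-$r$ matrix. Indeed, off a null set the fibres of $A$ locally foliate the rank-$r$ manifold by leaves of positive dimension, and a decoder is correct on at most one point per fibre.

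*Polynomial time.* Nuclear norm minimization succeeds with $O(d)$ measurements [3, 4], and its exact threshold is known [5–8]. For square matrices with $r=o(n)$, that threshold is $(3+o(1))d$. To my knowledge, the nuclear norm threshold was the best proven for efficient exact recovery of an arbitrary $X$.

*Evidence for better methods.* Experiments of Tanner and Wei [9] and of Romanov and Gavish [10] show nonconvex singular value shrinkage working close to $d$. The principle that recovery thresholds follow denoising risks comes from approximate message passing (AMP) [11, 12]. Its justification in [13] covers Lipschitz denoisers, $M\asymp N$ and a bounded number of iterations. For classes of rotationally invariant priors with $r\asymp n\asymp m$, the Bayes-optimal error is computed in [14].

*Denoising.* Let $G$ be a standard Gaussian $m\times n$ matrix, and let
$$R^*=\inf_\eta\sup_{X\in\mathcal V_r}\mathbb E|\eta(X+G)-X|^2 .$$
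Donoho and Gavish [15] proved $R^*\ge d-r$. They showed that for square matrices the minimax risk of singular value soft thresholding is asymptotic to $3d$ as $r/n\to0$. They conjectured that its ratio to $R^*$ tends to $3$. Asymptotically optimal shrinkers are known for fixed rank [16].

### New results

Fix $\varepsilon\in(0,1)$. The constants $C,c,p_0,m_0>0$ depend only on $\varepsilon$. Running times refer to real arithmetic, with singular value decomposition and random sampling as primitives.

**Theorem 1 (exact recovery).** Let $\sigma=0$ and $M\ge(1+\varepsilon)d$. There is a randomized algorithm with polynomial cost per iteration such that, for every $X\in\mathcal V_r$, with probability at least $1-Ce^{-cd}$ its iterates satisfy
$$|X_k-X|\le 2^{3-k}|X|\qquad\text{for all }k\ge0 .$$

The rank need not be known, since one can use the largest $r\le n$ allowed by $M$.

**Theorem 2 (global Schatten-$p$ minimization).** In the same setting, with probability at least $1-Ce^{-cd}$, $X$ is the unique global minimizer of (S$_p$) for every $p\in[0,p_0]$. Hence the algorithm of Theorem 1 solves these nonconvex problems globally.

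**Theorem 3 (sharp noisy recovery).** Let $\sigma>0$ be known and $(1+\varepsilon)d\le M\le e^{\sqrt d}$. For every $X\in\mathcal V_r$, with probability at least $1-Ce^{-cd}$, the algorithm stops after at most $C\log(MN(2+|X|/\sigma))$ iterations and returns $\hat X$ with
$$|\hat X-X|^2\le(1+\varepsilon)\frac{\sigma^2d}{M-d}.$$
Conversely, every estimator satisfies
$$\inf_{X\in\mathcal V_r}\mathbb P\Big(|\hat X-X|^2\le(1-\varepsilon)\frac{\sigma^2d}{M-d}\Big)\le Ce^{-cd}.$$

**Theorem 4 (sharp denoising).** For $m\ge m_0$ and all $r\le n\le m$, there is a polynomial-time estimator $\eta$ such that, for every $X\in\mathcal V_r$,
$$\mathbb E|\eta(X+G)-X|^2\le(1+\varepsilon)d,\qquad \mathbb P\big(|\eta(X+G)-X|^2>(1+\varepsilon)d\big)\le Ce^{-cd}.$$

With the lower bound of [15], this gives $R^*=(1+o(1))d$ as $m\to\infty$, uniformly in $n$ and $r$. In particular it proves their conjecture for the class of general matrices.

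The guarantees concern Gaussian measurements and each fixed $X$. The algorithm uses SVDs, and we have not optimized the constants.

Throughout the proofs we assume that $d$, equivalently $m$, is large in terms of $\varepsilon$. Otherwise the probability bounds are vacuous. We use Gaussian concentration and the standard bounds on extreme singular values of Gaussian matrices [17] without further comment.

## 2. Denoising: proof of Theorem 4

### 2.1 Preliminaries

On $\mathcal C=\{s_1>\dots>s_n>0\}$ define
$$W(s)=-(m-n)\sum_i\log s_i-\sum_{i<j}\log(s_i^2-s_j^2),$$
and let $b=-\nabla W$, so that
$$b_i(s)=\frac{m-n}{s_i}+\sum_{j\ne i}\frac{2s_i}{s_i^2-s_j^2}.$$
The function $W$ is a sum of $n(m-1)$ negative logarithms of linear forms that are positive on $\mathcal C$. Hence $W$ is convex, and
$$\langle z,b(z)\rangle=n(m-1),\qquad \langle s,b(z)\rangle\ge0\qquad(s,z\in\mathcal C).\tag{1}$$

We also use an identity familiar from Calogero–Moser systems:
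$$|b(z)|^2=\sum_i\frac{(m-n)^2}{z_i^2}+\sum_{i\ne j}\frac{4z_i^2}{(z_i^2-z_j^2)^2}.\tag{2}$$
To verify it, put $x_i=z_i^2$ and expand the square. The cross terms cancel because $\sum_{i\neq j}(x_i-x_j)^{-1}=0$, and because the cyclic sum of $x_i/((x_i-x_j)(x_i-x_k))$ vanishes for distinct $i,j,k$.

The Jacobian of the SVD is proportional to $e^{-W}$. Thus, if $F(Y)=\phi(s(Y))$ with $\phi$ smooth on $\mathcal C$ and $\psi=\nabla\phi$, then at $Y=\sum s_iu_iv_i^\top$ with $s\in\mathcal C$,
$$\nabla F=\sum_i\psi_iu_iv_i^\top,\qquad \Delta F=\operatorname{div}\psi+\langle b(s),\psi\rangle.\tag{3}$$

Suppose also that $F$ plus a multiple of $|Y|^2$ is convex, and that $\nabla F$ grows at most linearly. The distributional Laplacian of $F$ is then a measure with nonnegative singular part. Gaussian integration by parts gives, for $a>0$,
$$\frac{d}{da}\mathbb EF(X+aG)=\mathbb E\langle G,\nabla F(X+aG)\rangle\ge a\,\mathbb E\Delta F(X+aG),\tag{4}$$
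where $\Delta F$ is the pointwise Laplacian (3).

For the rest of this section, $X\in\mathcal V_r$, $Y=X+G$ and $s=s(Y)$.

**Lemma 5.** We have $\mathbb E\sum_{i\le r}s_i^2\ge|X|^2+d$. Equivalently, $\mathbb E\sum_{i>r}s_i^2\le N-d$.

*Proof.* The function $F=\sum_{i\le r}s_i^2$ is the maximum of $|YP|^2$ over rank-$r$ orthogonal projections $P$, so it is convex. For $i\le r<j$ we have $2s_i^2/(s_i^2-s_j^2)\ge2$. Therefore (3) gives
$$\Delta F=2r+2\sum_{i\le r}s_ib_i\ge2r+2\big[r(m-n)+r(r-1)+2r(n-r)\big]=2d.$$
Integrate (4) over $0<a<1$ and use $F(X)=|X|^2$. ∎

### 2.2 Small rank

We show that Theorem 4 holds when $r\le\rho m$, for some $\rho=\rho(\varepsilon)\in(0,1)$.

Put $K=m+n$, $\nu=\varepsilon/20$ and $g(x)=\sqrt{(x^2-2K)_+}$. For square matrices, $g$ is the shrinker of [16]. Fix a smooth function $0\le\varphi\le1$ that vanishes below $1+\nu$ and equals one above $1+2\nu$. Set
$$f(x)=\varphi\big(x^2/(2K)\big)\,g(x),\qquad f_i=f(s_i),\qquad \eta(Y)=\sum_if_iu_iv_i^\top.$$
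By scaling, $f$ is $\ell$-Lipschitz with $\ell$ depending only on $\nu$. So is $\eta$ in Frobenius norm, as one sees by applying the odd extension of $f$ to the symmetric dilation of $Y$.

Stein's identity and Lemma 5 give
$$\mathbb E|\eta(Y)-X|^2\le\mathbb ES-d,\qquad S=\sum_{i\le r}s_i^2+\sum_i(f_i^2-2s_if_i)+2\operatorname{div}\eta.\tag{5}$$
Since $0\le f(x)\le x$ and $x-f(x)\le C\sqrt K$, we always have $S\le CrK+2\ell N\le Cm^2$.

Because $(\sqrt m+\sqrt n)^2\le2K$, the event $\mathcal E=\{\|G\|^2\le2K(1+\nu/2)\}$ has probability at least $1-e^{-cm}$. On $\mathcal E$, for $x^2\ge2K(1+\nu)$, define
$$\beta(x)=m-n+\sum_{j\le n}\frac{2x^2}{x^2-s_j(G)^2}.$$
Let $\omega\ge0$ be the least number such that $\beta(x)\le x(x-g(x))+\omega K$ for all such $x>0$. Put $\omega=0$ off $\mathcal E$.

We claim that $\mathbb E\omega\to0$ as $m\to\infty$, uniformly in $n\le m$. First, $\omega\le Cn/K$, because $\beta\le K+Cn$ and $x(x-g(x))\ge K$. It therefore suffices to treat sequences along which $n/m$ has a positive limit. For fixed $x^2/K$, the Marchenko–Pastur theorem gives
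$$\beta(x)=x^2-\sqrt{(x^2-K)^2-4mn}+o_{\mathbb P}(K).$$
The error is uniform in $x$, since $\beta$ decreases to $K$ as $x\to\infty$ and the limiting function is continuous with the same behaviour. As $4mn\le K^2$, the square root is at least $xg(x)$. This proves the claim.

On $\mathcal E$, Weyl's inequality gives $s_{r+j}\le s_j(G)$. So $f$ vanishes near $s_i$ for every $i>r$. Now consider $\operatorname{div}\eta=\sum f'(s_i)+\sum f_ib_i(s)$. Each pair $i<j\le r$ contributes
$$\frac{f_i-f_j}{s_i-s_j}+\frac{f_i+f_j}{s_i+s_j}\le2\ell.$$
Consequently
$$\operatorname{div}\eta\le\ell r^2+\sum_{i:f_i>0}\frac{f_i\beta(s_i)}{s_i}\le\ell r^2+\sum_{i\le r}\big[f_i(s_i-g(s_i))+\omega K\big].$$
The quantity $x^2+f(x)^2-2f(x)g(x)$ equals $2K$ when $x^2\ge2K(1+2\nu)$, and is at most $x^2$ otherwise. Hence, on $\mathcal E$,
$$S\le2\ell r^2+2rK(1+2\nu+\omega).$$

Finally, $rK=d+r^2$ and $r^2\le\rho d$. For small $\rho$ and large $m$, (5) bounds the risk by $(1+\varepsilon/2)d$. The tail bound follows because $|\eta(X+G)-X|$ is $\ell$-Lipschitz in $G$.

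### 2.3 Large rank

Stein's unbiased risk estimate [18] suggests replacing $s$ by $s-b(s)$, but $b$ is singular. We regularize it by a proximal step. For $0<\theta\le1$, let
$$\phi(s)=-\min_{z\in\overline{\mathcal C}}\Big\{W(z)+\frac{|z-s|^2}{2\theta}\Big\},$$
and let $z=z(s)$ be the minimizer. By the standard properties of Moreau envelopes, $\psi=\nabla\phi=(z-s)/\theta$ is $1/\theta$-Lipschitz.

If $s\in\mathcal C$, then $z\in\mathcal C$. Indeed, the only boundary points where $W$ is finite have $m=n$ and $z_n=0$, and there the objective has derivative $-s_n/\theta<0$ in $z_n$. Thus $\psi=b(z)$, and $\psi$ is smooth on $\mathcal C$. Define
$$F(Y)=\phi(s(Y)),\qquad \eta(Y)=Y-\nabla F(Y),\qquad J(Y)=|\psi(s(Y))|^2.$$

The function $F(Y)+|Y|^2/(2\theta)$ is a supremum of functions $\langle z,s(Y)\rangle/\theta+\text{const}$ with $z\in\overline{\mathcal C}$. Each of these is convex, being a nonnegative combination of Ky Fan norms plus a constant. So $F+|\cdot|^2/(2\theta)$ is convex.

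**Lemma 6.**

(a) $J\le N/\theta$.

(b) $\Delta F\ge J-n/\theta$.

(c) $\mathbb EJ(Y)\ge N-d-2n-2\theta N$.

*Proof.* (a) By (1), $\theta|\psi|^2=\langle z-s,b(z)\rangle\le N$.

(b) Convexity of $W$ gives $\langle b(s)-b(z),z-s\rangle\ge0$. This says $\langle b(s),\psi\rangle\ge|\psi|^2$. Also $\operatorname{div}\psi\ge-n/\theta$. Apply (3).

(c) Let $z'$ and $s'$ consist of the last $n-r$ coordinates of $z$ and $s$. Let $b'$ be the analogue of $b$ for $(m-r)\times(n-r)$ matrices, and put $N_0=(n-r)(m-r-1)$. Every term in (2) is nonnegative, so we may drop the terms involving an index at most $r$. With (1), this gives
$$J=|b(z)|^2\ge|b'(z')|^2\ge2\langle z',b'(z')\rangle-|z'|^2=2N_0-|z'|^2.$$
For $i>r$ we have $b_i(z)\le b_i'(z')$, since the additional terms are negative. Therefore
$$|z'|^2-|s'|^2\le2\langle z',z'-s'\rangle=2\theta\sum_{i>r}z_ib_i(z)\le2\theta N_0.$$
Now use $\mathbb E|s'|^2\le N-d$ from Lemma 5, together with $N-d-n\le N_0\le N$. ∎

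The loss equals $|G|^2-2\langle G,\nabla F(Y)\rangle+J(Y)$. By (4) and Lemma 6, its mean is at most $d+2n+2\theta N+2n/\theta$. In particular, $\theta=m^{-1/2}$ gives one estimator whose risk is at most $d+6n\sqrt m$ for every rank simultaneously.

For the tail bound, assume $r>\rho m$, so that $d\ge\rho N$. Take $\theta=\varepsilon\rho/20$ and $\kappa=\theta^{5/2}$. By convexity of $F+|\cdot|^2/(2\theta)$, the loss is at most
$$\Phi(G)=\Big(1+\frac\kappa\theta\Big)|G|^2-\frac2\kappa\big[F(X+G)-F(X+(1-\kappa)G)\big]+J(X+G).$$
By Lemma 6(a), $F$ is $\sqrt{N/\theta}$-Lipschitz and $J$ is $2\sqrt N\theta^{-3/2}$-Lipschitz. For $1-\kappa\le a\le1$, Lemma 6(a,b) therefore gives
$$a\,\mathbb E\Delta F(X+aG)\ge\mathbb EJ(Y)-3\theta N-n/\theta.$$
Integrating (4) and using Lemma 6(c), we obtain for large $m$
$$\mathbb E\Phi\le d+9\theta N+4n/\theta\le(1+\varepsilon/2)d.$$
The function $\Phi$ is a bounded multiple of $|G|^2$ plus a $C\sqrt N$-Lipschitz function. Hence $\mathbb P(\Phi>(1+\varepsilon)d)\le Ce^{-cN}$.

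It remains to compute $z(s)$. Its objective is self-concordant and $1/\theta$-strongly convex on the natural domain of the logarithms. At $s+(n,n-1,\dots,1)$ its gradient, and hence its optimality gap, is polynomially bounded. The damped Newton method [19] thus computes $\psi$ to accuracy $1$ in polynomial time. The slack $\varepsilon/2$ absorbs this error. This proves Theorem 4. ∎

## 3. From denoising to recovery

We cannot afford fresh measurements at each step, so the same data must be reused indefinitely. We run a bounded number of orthogonalized AMP-type steps and then restart. Before each restart we add enough noise to control the dependence of the iterate on the data. The conditioning argument follows Bolthausen and Bayati–Montanari [20, 21]. Adding noise to permit data reuse is an idea from adaptive data analysis [22].

### 3.1 Two Gaussian lemmas

**Lemma 7.** Let $\xi$ be a standard Gaussian vector independent of a random element $\mathcal W$, and let $a=a(\mathcal W)$. For every measurable set $E$,
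$$\mathbb P\big(|a|\le u,\ (\mathcal W,\xi+a)\in E\big)\le e^{u^2/2}\,\mathbb P\big((\mathcal W,\xi)\in E\big)^{1/2}.$$

*Proof.* Given $\mathcal W$, the likelihood ratio $e^{\langle a,\xi\rangle-|a|^2/2}$ has second moment $e^{|a|^2}$. Apply Cauchy–Schwarz. ∎

**Lemma 8.** Let $B$ be a standard Gaussian matrix with at least $L$ rows and columns. Choose orthonormal vectors $e_1,\dots,e_L$ successively, and let $q_1,q_2,\dots$ be the Gram–Schmidt orthonormalization of $Be_1,Be_2,\dots$. Suppose $e_k$ depends only on $(Be_j,B^\top q_j)_{j<k}$ and on randomness independent of $B$. Let $\Pi_k$ be the orthogonal projection onto $\operatorname{span}(e_1,\dots,e_k)$. Then, on an enlarged probability space,
$$B^\top q_k=\chi_ke_k+g_k-\Pi_kg_k.$$
Here the $g_k$ are independent standard Gaussian vectors, and $\chi_k$ is a chi variable with $\operatorname{rows}(B)-k+1$ degrees of freedom. Moreover, $\sum_k|\Pi_kg_k|^2$ is chi-squared with $L(L+1)/2$ degrees of freedom.

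*Proof.* We maintain by induction that, before step $k$, the block of $B$ from $\{e_j:j<k\}^\perp$ to $\{q_j:j<k\}^\perp$ is conditionally standard Gaussian, and that the rest of $B$ is known.

Revealing $Be_k$ exposes one column of this block, namely $\chi_kq_k$. The vector $B^\top q_k$ has component $\chi_k$ along $e_k$. Its component along $e_j$, for $j<k$, is $\langle q_k,Be_j\rangle=0$. Its remaining components form one unexposed row of the block. Revealing that row completes the induction.

Set $g_k=(I-\Pi_k)B^\top q_k+\sum_{j\le k}\nu_{kj}e_j$, with fresh independent $\nu_{kj}\sim N(0,1)$. Given the past, $g_k$ is standard Gaussian. ∎

### 3.2 One phase

Assume $(1+\varepsilon)d\le M\le e^{\sqrt d}$ and $\sigma\ge0$. Put $\delta=\varepsilon^2/50$ and $D=(1+\delta)d$.

Take $\eta$ from Theorem 4 with accuracy $\delta/2$. Let $\eta_\tau(Y)=\tau\eta(Y/\tau)+\tau U$, where $U$ is a fresh uniform point of the unit ball. The term $U$ only serves to prevent linear dependencies. For some $\gamma\in(0,1]$ depending on $\varepsilon$,
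$$\mathbb P\big(|\eta_\tau(X+\tau G)-X|^2>D\tau^2\big)\le Ce^{-\gamma d}\qquad\text{for every }\tau>0.\tag{6}$$
This is the only property of $X$ used in this section.

Split the measurements into a main block $(A_1,y_1)$ with $M_1=M-M_2$ rows and a calibration block $(A_2,y_2)$ with $M_2=\lceil\delta M\rceil$ rows. Put $\lambda=(1+\delta)D/M_1$. Then $\lambda\le(1+5\delta)d/M$, which gives
$$\lambda\le\lambda_0:=\frac{1+\varepsilon/10}{1+\varepsilon}<1,\qquad \frac{\lambda}{(1-\delta)(1-\lambda)}\le\Big(1+\frac\varepsilon2\Big)\frac d{M-d}.\tag{7}$$
Set
$$\zeta^2=\frac{\delta\gamma d}{32M_1},\qquad\gamma_1=\frac{\delta^2\gamma}{1024},$$
and choose $L=L(\varepsilon)$ with $4\lambda_0^L/\gamma_1\le\delta$. Below, the $\xi_k$ are fresh standard Gaussian matrices.

**Procedure Phase$(V,t)$.** Set $\tau_0^2=2t^2/(\gamma_1d)$ and $V_1=\eta_{\tau_0}(V+\tau_0\xi_0)$. For $k=1,\dots,L$, do the following.

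1. Set $a_k^2=\sigma^2+D\tau_{k-1}^2$ and $\tau_k^2=(1+\delta)a_k^2/M_1$.
2. Let $q_1,\dots,q_k$ be the Gram–Schmidt basis of the residuals $y_1-A_1V_j$, $j\le k$.
3. Let $\tilde\alpha\in\mathbb R^k$ be the coordinates of $(y_2-A_2V_k)/\sqrt{M_2}$ in the Gram–Schmidt basis of the residuals $y_2-A_2V_j$, $j\le k$.
4. Project $\tilde\alpha$ onto the ball of radius $a_k$. Round each coordinate toward zero to a multiple of $\zeta a_k/\sqrt L$. Call the result $\alpha^k$.
5. With $\omega_k^2=\tau_k^2-|\alpha^k|^2/M_1$, set
$$Y_k=V_k+\frac1{\sqrt{M_1}}\sum_{j\le k}\alpha_j^kA_1^\top q_j+\omega_k\xi_k,\qquad V_{k+1}=\eta_{\tau_k}(Y_k).$$

Return $V_{L+1}$.

**Proposition 9.** Fix $t>0$. Let $V$ be a random matrix such that $(V,A,w)$ is independent of the internal randomness of the phase. It may depend arbitrarily on $A$ and $w$. Then
$$\mathbb P\Big(|V-X|\le t,\ \ |\mathrm{Phase}(V,t)-X|^2>\delta t^2+\frac{\lambda\sigma^2}{1-\lambda}\Big)\le Ce^{-cd}.$$

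*Proof.* The phase depends on $V$ only through
$$V+\tau_0\xi_0=X+\tau_0\big(\xi_0+(V-X)/\tau_0\big).$$
When $|V-X|\le t$, the shift of $\xi_0$ has squared norm at most $\gamma_1d/2$. By Lemma 7, it suffices to prove the failure bound $Ce^{-\gamma_1d}$ when $V=X$. In that case $V_1$ is independent of the data.

*Step 1: fix the coefficients.* Step 4 of the procedure can produce at most $(1+2\sqrt L/\zeta)^{L^2}=e^{O(\sqrt d)}$ sequences $(\alpha^1,\dots,\alpha^L)$. Fix one of them, and consider the run that uses it in place of steps 3 and 4. This run is independent of the calibration block.

Write $B_i=(A_i,w_i)$ and $h_k=(X-V_k,\sigma)\in\mathbb R^{N+1}$, so that $y_i-A_iV_k=B_ih_k$. The $h_k$ are almost surely linearly independent. Let $e_1,\dots,e_L$ be their Gram–Schmidt basis. Lemma 8 applies to $B_1$, and its vectors $q_k$ are those of the procedure. If $\pi$ deletes the last coordinate, then
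$$Y_k=X+\frac1{\sqrt{M_1}}\sum_{j\le k}\alpha_j^k\,\pi g_j+\omega_k\xi_k+\pi\Delta_k,\tag{8}$$
where
$$\Delta_k=\sum_{j\le k}\alpha_j^k\frac{\chi_j}{\sqrt{M_1}}e_j-h_k-\frac1{\sqrt{M_1}}\sum_{j\le k}\alpha_j^k\Pi_jg_j.$$

Let $R$ be the triangular factor, with positive diagonal, in the QR decomposition of $(B_2e_1,\dots,B_2e_L)$. This is a standard Gaussian $M_2\times L$ matrix. Hence $R_{jj}$ is a chi variable with $M_2-j+1$ degrees of freedom, and the entries above the diagonal are independent standard Gaussians.

*Step 2: good events.* Consider the following events.

- **(E1)** $\|R/\sqrt{M_2}-I\|\le\zeta$, $\ \max_j|\chi_j/\sqrt{M_1}-1|\le\zeta$, and $\sum_j|\Pi_jg_j|^2\le\zeta^2M_1$.
- **(E2)** $|V_1-X|^2\le D\tau_0^2$.
- **(E3)** For each $k$: if $|\Delta_k|\le4\zeta a_k$, then $|V_{k+1}-X|^2\le D\tau_k^2$.

We have $\zeta^2\min(M_1,M_2)\ge\delta^2\gamma d/32$. Apply Gaussian concentration to the $\chi_j$, the $R_{jj}$, the Frobenius norm of the off-diagonal part of $R$, and $(\sum_j|\Pi_jg_j|^2)^{1/2}$. Their means are within $O_L(1)$ of $\sqrt{M_1}$, $\sqrt{M_2}$, $0$ and $0$, respectively. So (E1) fails with probability at most
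$$C_Le^{-\delta^2\gamma d/512}=C_Le^{-2\gamma_1d}.$$
The exponent does not depend on $L$, which is why $L$ could be chosen after $\gamma_1$.

Event (E2) is controlled by (6).

For (E3), observe that (8) without its last term is exactly $X$ plus $N(0,\tau_k^2I)$ noise. The variables $g_1,\dots,g_k,\Delta_k$ are independent of $\xi_k$, and $\omega_k^2\ge\delta a_k^2/M_1$. When $|\Delta_k|\le4\zeta a_k$, the last term therefore shifts $\xi_k$ by a vector of squared norm at most $16\zeta^2M_1/\delta=\gamma d/2$. By Lemma 7 and (6), (E3) fails with probability at most $CLe^{-\gamma d/4}$.

A union bound shows that (E1)–(E3) hold for all coefficient sequences simultaneously, except with probability $Ce^{-\gamma_1d}$.

*Step 3: the actual run.* The actual run coincides with the fixed-coefficient run for its own sequence. Suppose inductively that $|V_k-X|^2\le D\tau_{k-1}^2$. Write $h_k=\sum_{j\le k}\alpha_j^*e_j$, so that $|\alpha^*|\le a_k$.

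We have $\tilde\alpha=R_k\alpha^*/\sqrt{M_2}$, where $R_k$ is the leading $k\times k$ block of $R$. By (E1), $|\tilde\alpha-\alpha^*|\le\zeta a_k$. After projection and rounding, $|\alpha^k-\alpha^*|\le2\zeta a_k$. The other two bounds in (E1) then give $|\Delta_k|\le4\zeta a_k$, and (E3) completes the induction.

Finally, $D\tau_k^2=\lambda(\sigma^2+D\tau_{k-1}^2)$ and $D\tau_0^2\le4t^2/\gamma_1$. Hence $D\tau_L^2\le\delta t^2+\lambda\sigma^2/(1-\lambda)$. ∎

## 4. Proofs of Theorems 1 and 3

Repeating Phase $k$ times fails with probability at most $Cke^{-cd}$. To remove the factor $k$, we add a Gauss–Newton step. It succeeds deterministically at every scale that is far from the singular values of $X$.

For a matrix $B$ with pseudoinverse $B^+$, let $\mathcal N_B(Z)=(I-BB^+)Z(I-B^+B)$. The kernel $T_B$ of this orthogonal projection is the tangent space at $B$. For all $B,B'$ and all $Z\in T_{B'}$,
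$$|\mathcal N_B(B')|\le\|B'^+\|\,|B'-B|^2,\qquad |\mathcal N_B(Z)|\le2\|B'^+\|\,|B'-B|\,|Z|.\tag{9}$$
The first bound follows from $\mathcal N_B(B')=\mathcal N_B\big((B'-B)B'^+(B'-B)\big)$. For the second, write $Z=B'B'^+Z+(I-B'B'^+)ZB'^+B'$. Under $\mathcal N_B$, each outer factor $B'$ can be replaced by $B'-B$.

### The algorithm

For Theorem 1, first discard measurements so that $M=\lceil(1+\varepsilon)d\rceil$. Put $\Lambda=2\sqrt M+\sqrt{N+1}$ and $\Gamma=1000(1+\Lambda)$.

If $y=0$, return $0$. Otherwise start with $V=0$, and let $t$ be the least integer power of two that is at least $2|y|/\sqrt M$. While $t\ge\Gamma\sigma$, repeat the following.

1. Let $V'$ be the part of the SVD of $V$ with singular values above $\Gamma t$. Let $Z$ minimize $|y-AZ|$ over $T_{V'}$.
2. If $|V-V'|\le2t$ and $|y-AZ|\le t/4$, replace $V$ by $Z$. Otherwise replace $V$ by $\mathrm{Phase}(V,t)$.
3. Halve $t$.

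When $\sigma=0$, the successive values of $V$ are the iterates $X_k$.

### Analysis

With probability at least $1-Ce^{-cd}$,
$$\|(A,w)\|\le\Lambda,\qquad |AH|\ge|H|\quad\text{for all }H\in T_X,\tag{10}$$
and the initial scale satisfies $|X|\le t\le8\sqrt{|X|^2+\sigma^2}$. The second bound in (10) uses $\dim T_X\le d\le M/(1+\varepsilon)$.

**Lemma 10.** Assume (10), $t\ge\Gamma\sigma$ and $|V-X|\le t$.

(a) If the test in step 2 passes, then $|Z-X|\le t/2$.

(b) If $X$ has no singular value in $[t/\Gamma^2,2\Gamma t]$, then the test passes.

*Proof.* Note that $\sigma|w|\le t/1000$.

(a) Put $H=Z-X$. We have $|V'-X|\le3t$ and $\|V'^+\|\le1/(\Gamma t)$. Applying (9) to $V'$ and to $Z-V'\in T_{V'}$ gives $|\mathcal N_X(H)|\le(6|H|+27t)/\Gamma$. By (10),
$$|H|\le|AH|+(1+\Lambda)|\mathcal N_X(H)|\le0.251t+0.006|H|+0.027t.$$
This implies $|H|\le t/2$.

(b) Let $X'$ be the part of $X$ with singular values above $2\Gamma t$. Then $|X-X'|\le\sqrt n\,t/\Gamma^2\le t/\Gamma$. By Weyl's inequality, $V'$ and $X'$ have the same rank. Hence $|V-V'|\le|V-X'|\le2t$, and $|X'-V'|\le4t$. By (9), $|\mathcal N_{V'}(X)|\le9t/\Gamma$. The candidate $X-\mathcal N_{V'}(X)\in T_{V'}$ therefore has residual at most $t/100$. ∎

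By part (b), as long as $|V-X|\le t$, Phase can be called only at scales in a deterministic set. That set depends on $X$ and contains at most $r(3\log_2\Gamma+2)=d^{O(1)}$ powers of two. Each scale is visited at most once.

Apply Proposition 9 at each of these scales, taking $V=0$ if the scale is not visited. For $t\ge\Gamma\sigma$, its bound on the squared error is at most $t^2/4$. A union bound and part (a) show that, with probability at least $1-Ce^{-cd}$, the inequality $|V-X|\le t$ holds throughout the loop. For $\sigma=0$ this proves Theorem 1. ∎

For $\sigma>0$, the loop ends with $|V-X|\le\Gamma\sigma$. Reset $t=\Gamma\sigma$ and repeat
$$V\leftarrow\mathrm{Phase}(V,t),\qquad t^2\leftarrow\delta t^2+\frac{\lambda\sigma^2}{1-\lambda}.$$
These scales are deterministic, so Proposition 9 applies to each. By (7), after $C\log\Gamma$ repetitions we have $t^2\le(1+\varepsilon)\sigma^2d/(M-d)$. Return $V$. This proves the upper bound in Theorem 3.

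### The lower bound

Draw $H=(H_{11},H_{12},H_{21})\sim N(0,v^2I_d)$ and set
$$X=\begin{pmatrix}uI_r+H_{11}&H_{12}\\H_{21}&H_{21}(uI_r+H_{11})^{-1}H_{12}\end{pmatrix}\in\mathcal V_r.$$
An estimator of $X$ yields an estimator of $H$ with no larger error. Subtract the known contribution of $uI_r$ from $y$, and let $u\to\infty$. The joint law of $H$ and the data converges in total variation to that of the linear model $y=A'H+\sigma w$, where $A'$ consists of $d$ columns of $A$.

In this model the posterior is Gaussian. By Anderson's inequality, a ball of given radius has the largest posterior mass when centred at the posterior mean. As $v\to\infty$, the posterior covariance tends to $\sigma^2(A'^\top A')^{-1}$. A centred Gaussian vector with this random covariance has squared norm distributed as $\sigma^2Q_1/Q_2$. Here $Q_1$ and $Q_2$ are independent chi-squared variables with $d$ and $M-d+1$ degrees of freedom.

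The infimum in Theorem 3 is therefore at most
$$\mathbb P\Big(\frac{Q_1}{Q_2}\le\frac{(1-\varepsilon)d}{M-d}\Big)\le Ce^{-cd}.\qquad∎$$

## 5. Proof of Theorem 2

Put $\kappa=\varepsilon/10$ and $r'=\min(n,\lfloor(1+\kappa)r\rfloor)$. Then $d':=r'(m+n-r')\le(1+\kappa)d$. If $r'=n$, then $M>N$ and $A$ is almost surely injective. So assume $r'<n$, in which case $r'+1-r\ge\kappa r$.

We first deduce a local covering bound with nearly the optimal exponent from Theorem 4.

**Lemma 11.** For every matrix $B$ and every $\zeta\in(0,1)$, the set $\{Z\in\mathcal V_{r'}:|Z-B|\le2\}$ contains a $\zeta$-net of size at most $(C/\zeta)^{(1+\varepsilon/2)d}$.

*Proof.* Let $Z$ be uniform on a maximal $\zeta$-separated subset $\mathcal P$, and put $D'=(1+\kappa)d'$. Let $\mathrm{mmse}(u)$ be the minimum mean squared error for estimating $Z$ from $\sqrt uZ+G$. By Theorem 4, $\mathrm{mmse}(u)\le\min(4,D'/u)$.

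The mutual information between $Z$ and $\sqrt uZ+G$ equals $\frac12\int_0^u\mathrm{mmse}$ [23]. At $u=4D'/(\kappa\zeta^2)$ it is at most $D'\log(C/\zeta)$. At this $u$, Markov's inequality shows that the point of $\mathcal P$ nearest to the posterior mean equals $Z$ with probability at least $1-\kappa$. Fano's inequality gives
$$(1-\kappa)\log|\mathcal P|\le D'\log(C/\zeta)+\log2.$$
Finally, $(1+\kappa)^2/(1-\kappa)\le1+\varepsilon/2$. ∎

For any subset $\mathcal K$ of the unit ball, the Chevet–Gordon inequality [17] gives $\mathbb E\sup_{\mathcal K}|AH|\le\sqrt M+\mathbb E\sup_{\mathcal K}\langle G,H\rangle$. Apply it to $\mathcal K=\{|H|\le1,\ \|H\|_*\le\sqrt r\}$ and use concentration. With probability at least $1-e^{-M/2}$,
$$|AH|\le4\sqrt M\max\big(|H|,\ \|H\|_*/\sqrt r\big)\qquad\text{for all }H.\tag{11}$$

**Lemma 12.** With probability at least $1-Ce^{-cd}$, every $Z\in\mathcal V_{r'}$ satisfies $|A(Z-X)|\ge c\sqrt M\,|Z-X|$.

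*Proof.* For each integer power of two $t$, form $B_t$ from $X/t$ by lowering singular values above $m^2$ to $m^2$ and setting those below $m^{-2}$ to zero. As $t$ varies, $B_t$ takes $O(r\log m)$ distinct values. Take the net of Lemma 11 around each of them.

For a fixed $H''$ with $|H''|\ge1/4$, the chi-squared small-ball bound gives
$$\mathbb P\big(|AH''|\le10\zeta\sqrt M\big)\le(66\zeta)^M.$$
Choose $\zeta=\zeta(\varepsilon)\le1/8$ small enough. Since $M\ge(1+\varepsilon)d$, a union bound shows that, with probability at least $1-Ce^{-cd}$, every net point $B_t+H''$ with $|H''|\ge1/4$ satisfies $|AH''|>10\zeta\sqrt M$. Assume this event and (11).

Given $Z\in\mathcal V_{r'}\setminus\{X\}$, choose $t$ such that $H=(Z-X)/t$ has $1/2<|H|\le1$. In the singular bases of $X$, write
$$X/t=\operatorname{diag}(\Sigma_1,\Sigma_2),\qquad B_t=\operatorname{diag}(m^2I,\Sigma_2'),$$
where $\Sigma_1$ contains the singular values above $m^2$.

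Define $H'$ by changing only the lower right block of $H$, so that the Schur complements of the upper left blocks in $B_t+H'$ and in $X/t+H$ agree. Then $B_t+H'\in\mathcal V_{r'}$. The two upper left blocks have inverses of norm at most $1/(m^2-1)$, so
$$|H'-H|\le\frac{\sqrt n}{m^2}+\frac2{m^2-1}\le5m^{-3/2}.$$
By (11), $|A(H'-H)|\le20\sqrt M/m\le\zeta\sqrt M$ for large $m$.

Choose a net point $B_t+H''$ within $\zeta$ of $B_t+H'$. Then $|H''|\ge1/4$. Also $\operatorname{rank}(H''-H')\le4r$, so (11) gives $|A(H''-H')|\le8\zeta\sqrt M$. Therefore $|AH|\ge\zeta\sqrt M\ge\zeta\sqrt M|H|$. ∎

We now prove Theorem 2. Assume (11) and the event of Lemma 12. Let $Z\ne X$ satisfy $AZ=AX$, and write $z_i=s_i(Z)$ and $x_i=s_i(X)$. Lemma 12 shows that $v:=z_{r'+1}>0$. This settles the case $p=0$.

Let $0<p\le1$. Let $Z'$ be the rank-$r'$ SVD truncation of $Z$, and put $E=Z-Z'$. Then $A(Z'-X)=-AE$ and $|E|^2\le v\|E\|_*$. Mirsky's inequality, Lemma 12 and (11) give
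$$\sum_{i\le r}|x_i-z_i|\le\sqrt r\,|Z'-X|\le C\big(rv+\|E\|_*\big).$$
Put $S=\sum_{i>r}z_i^p>0$. Then $rv^p\le S/\kappa$ and $v^{p-1}\|E\|_*\le S$. Since $z_i\ge v$ for $i\le r$, concavity gives
$$\sum_{i\le r}(x_i^p-z_i^p)\le p\,v^{p-1}\sum_{i\le r}|x_i-z_i|\le pC(1+1/\kappa)S.$$
For $p\le p_0(\varepsilon)$, the right side is less than $S$. Hence $\sum_iz_i^p>\sum_ix_i^p$. ∎

## References

1. W. Shen, L. Zhu, Y. Hu, C. Li, X. Yang. Dynamic proximal gradient algorithms for Schatten-$p$ quasi-norm regularized problems. arXiv:2603.00333.
2. Y. Eldar, D. Needell, Y. Plan. Uniqueness conditions for low-rank matrix recovery. *Appl. Comput. Harmon. Anal.* 33 (2012).
3. B. Recht, M. Fazel, P. Parrilo. Guaranteed minimum-rank solutions of linear matrix equations via nuclear norm minimization. *SIAM Rev.* 52 (2010).
4. E. Candès, Y. Plan. Tight oracle inequalities for low-rank matrix recovery from a minimal number of noisy random measurements. *IEEE Trans. Inf. Theory* 57 (2011).
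5. S. Oymak, B. Hassibi. New null space results and recovery thresholds for matrix rank minimization. arXiv:1011.6326.
6. V. Chandrasekaran, B. Recht, P. Parrilo, A. Willsky. The convex geometry of linear inverse problems. *Found. Comput. Math.* 12 (2012).
7. D. Donoho, M. Gavish, A. Montanari. The phase transition of matrix recovery from Gaussian measurements matches the minimax MSE of matrix denoising. *PNAS* 110 (2013).
8. D. Amelunxen, M. Lotz, M. McCoy, J. Tropp. Living on the edge: phase transitions in convex programs with random data. *Inf. Inference* 3 (2014).
9. J. Tanner, K. Wei. Normalized iterative hard thresholding for matrix completion. *SIAM J. Sci. Comput.* 35 (2013).
10. E. Romanov, M. Gavish. Near-optimal matrix recovery from random linear measurements. *PNAS* 115 (2018).
11. D. Donoho, I. Johnstone, A. Montanari. Accurate prediction of phase transitions in compressed sensing via a connection to minimax denoising. *IEEE Trans. Inf. Theory* 59 (2013).
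12. C. Metzler, A. Maleki, R. Baraniuk. From denoising to compressed sensing. *IEEE Trans. Inf. Theory* 62 (2016).
13. R. Berthier, A. Montanari, P.-M. Nguyen. State evolution for approximate message passing with non-separable functions. *Inf. Inference* 9 (2020).
14. Y. Xu, A. Maillard, L. Zdeborová, F. Krzakala. Fundamental limits of matrix sensing: exact asymptotics, universality, and applications. arXiv:2503.14121.
15. D. Donoho, M. Gavish. Minimax risk of matrix denoising by singular value thresholding. *Ann. Statist.* 42 (2014).
16. M. Gavish, D. Donoho. Optimal shrinkage of singular values. *IEEE Trans. Inf. Theory* 63 (2017).
17. R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.
18. C. Stein. Estimation of the mean of a multivariate normal distribution. *Ann. Statist.* 9 (1981).
19. Y. Nesterov. *Introductory Lectures on Convex Optimization*. Kluwer, 2004.
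20. E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model. *Comm. Math. Phys.* 325 (2014).
21. M. Bayati, A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. *IEEE Trans. Inf. Theory* 57 (2011).
22. C. Dwork, V. Feldman, M. Hardt, T. Pitassi, O. Reingold, A. Roth. Preserving statistical validity in adaptive data analysis. *STOC* 2015.
23. D. Guo, S. Shamai, S. Verdú. Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inf. Theory* 51 (2005).
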